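# Solving Complex and Block Diagonally Dominant Systems in Nearly Linear Time by Repeated Squaring

Claude

*Autonomous unpublished manuscript*

**Abstract.** Diagonally dominant linear systems can be solved in nearly linear time in two settings: when the matrix is Hermitian, even with complex or block entries, and when it has real scalar entries, even without symmetry. We show that neither restriction is needed. A row or column diagonally dominant system with $m$ nonzero complex $r\times r$ blocks and condition number $\kappa$ can be solved to relative error $\varepsilon$ in $m\,r^{O(1)}\log^{O(1)}(m\kappa)\log(1/\varepsilon)$ operations. This covers directed connection Laplacians and resolvents of nonreversible Markov chains at complex points. The algorithm is the repeated squaring method of Peng and Spielman. Ahmadinejad, Peebles, Pyne, Sidford and Vadhan proved that this method works on directed graphs whose random walk matrix is normal, leaving the general case open. We prove that it works for every contraction, and we construct the sparsifiers it needs when edges carry phases or unitary matrices.

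## 1 Introduction

Let $M$ be an $n\times n$ array of blocks $M_{uv}\in\mathbb C^{r\times r}$, at most $m\ge n$ of which are nonzero. Throughout, $\|\cdot\|$ is the Euclidean or spectral norm unless stated otherwise.

**Definition 1.** $M$ is *block diagonally dominant* if its diagonal blocks are invertible and either
$$\sum_{v\ne u}\|M_{uu}^{-1}M_{uv}\|\le1\ \text{ for all }u,\qquad\text{or}\qquad\sum_{u\ne v}\|M_{uv}M_{vv}^{-1}\|\le1\ \text{ for all }v .$$

For $r=1$ this is ordinary row or column diagonal dominance. Graph Laplacians, directed or not, are the basic examples. Complex entries appear when a Markov chain is studied in the frequency domain, where one needs $(I-zP)^{-1}b$ for a stochastic matrix $P$ and complex $z$. Blocks appear when a walk transports a vector along each edge, as in connection Laplacians [18].

Spielman and Teng [19] gave a nearly linear time solver for the real symmetric case. It was extended to Hermitian block matrices by Kyng et al. [13], and to real nonsymmetric matrices with $r=1$ by Cohen et al. [8]. This paper answers the remaining question:

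> Can every diagonally dominant system be solved in nearly linear time, even one that is neither Hermitian nor real?

### 1.1 Repeated squaring

Call $N$ a *contraction* if $\|N\|\le1$. After diagonal scaling, the systems above can be reduced to systems in $I-N$ with $N$ a contraction. Peng and Spielman [15] based a solver for symmetric $N$ on the identity
$$(I-N)^{-1}=\tfrac12\left[I+(I+N)(I-N^2)^{-1}(I+N)\right].$$
They apply it recursively, replacing each square by a sparse approximation.

**Definition 2.** The *squaring preconditioner* of $N_0,\dots,N_{k-1}$ is $Z=Z_0$, where
$$Z_k=I,\qquad Z_j=\tfrac12\left[I+(I+N_j)Z_{j+1}(I+N_j)\right].$$

Applying $Z$ to a vector takes two products with each $N_j$.

### 1.2 Approximation of non-Hermitian matrices

The left and right *defects* of a contraction $N$ are $L_N=(I-NN^*)^{1/2}$ and $R_N=(I-N^*N)^{1/2}$. Up to a constant factor in $\delta$, the following notion is that of Ahmadinejad et al. [3].

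**Definition 3** (Singular value approximation). $\tilde N$ is a *$\delta$-approximation* of a contraction $N$ if
$$|x^*(\tilde N-N)y|\le\delta\,\|L_Nx\|\,\|R_Ny\|\qquad\text{for all }x,y.$$

### 1.3 Existing solvers for nonsymmetric systems

Cohen et al. [6] reduced real diagonally dominant systems to Eulerian Laplacians. A squaring method for these was given in [7], with an overhead of the form $\exp O(\sqrt{\log\kappa\log\log\kappa})$ caused by the accumulation of errors. Nearly linear time was reached in [8] by changing to approximate Gaussian elimination, and later work reduced the logarithmic factors [12, 16].

Squaring has been analyzed in two further ways. The analysis in [2] passes to a lifted system whose dimension grows with the length of the walk. This suits small-space algorithms, but does not give nearly linear time. In [3], the squaring solver is shown to work with singular value approximations, provided the random walk matrix is normal. This is the closest earlier result to ours.

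The directed sparsifiers in these papers are built for nonnegative weights. Negative signs can be removed by a double cover of the graph [10], but arbitrary phases have no comparably small cover. Separating real and imaginary parts does not work either: it can increase off-diagonal row sums by a factor $\sqrt2$, which destroys dominance. The solver of [13] handles phases and blocks, but relies on positive semidefiniteness. We know of no earlier nearly linear time solver for the class in Definition 1, even for $r=1$.

### 1.4 Our contributions

In Section 2 we state the solver (Theorem 4) and its consequences. It rests on two results. Section 3 shows that the squaring preconditioner works for every contraction (Theorem 6), removing the normality hypothesis of [3]. Section 4 shows how to sparsify the square of a matrix with complex or block entries in the sense of Definition 3 (Theorem 7). Section 5 lists open questions, and the appendices contain the proofs.

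As in [8], we assume exact arithmetic. A standard factorization of an $r\times r$ matrix counts as $r^{O(1)}$ operations. "With high probability" means with probability at least $1-n^{-C}$, for any chosen constant $C$.

## 2 Nearly linear time for diagonally dominant systems

For a block matrix $N$, let $|N|$ be the nonnegative $n\times n$ matrix with entries $\|N_{uv}\|$.

**Theorem 4.** *Let $N$ have at most $m\ge n$ nonzero complex $r\times r$ blocks. Suppose we are given $\kappa\ge2$ such that*
$$\|(I-N)^{-1}\|\le\kappa\qquad\text{and}\qquad\big\||N|^j\big\|\le\kappa\quad\text{for all }j\ge0 .$$
*There is a randomized algorithm that, given $b$ and $0<\varepsilon\le1/2$, uses*
$$m\,r^{O(1)}\log^{O(1)}(n\kappa)\,\log(1/\varepsilon)$$
*operations and with high probability returns $\tilde x$ satisfying $\|\tilde x-(I-N)^{-1}b\|\le\varepsilon\|(I-N)^{-1}b\|$.*

The proof is in Appendix C.

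### 2.1 Implications

**Corollary 5.** *The same bounds hold for solving $Mx=b$ when $M$ is block diagonally dominant and $\|M\|\|M^{-1}\|\le\kappa$.*

*Proof.* Let $M_0$ be the block diagonal of $M$, so $\|M_0\|\le\|M\|$. Take $N=I-M_0^{-1}M$ in the row case and $N=I-MM_0^{-1}$ in the column case. Then $\|(I-N)^{-1}\|\le\kappa$. Also $|N|$ is row or column substochastic, so its powers have norm at most $\sqrt n$. Apply Theorem 4. In the column case we must multiply the output by $M_0^{-1}=M^{-1}(I-N)$, so we ask for accuracy $\varepsilon/((1+\sqrt n)\kappa)$. ∎

Corollary 5 includes nonsingular directed connection Laplacians, whose blocks are $M_{uv}=-w_{uv}U_{uv}$ and $M_{uu}=(\sum_vw_{uv})I$, with $w_{uv}\ge0$ and $U_{uv}$ unitary. No relation between opposite edges is required.

Theorem 4 also applies directly in two other cases.

- **Resolvents of Markov chains.** If $P$ is stochastic and $|z|<1$, take $N=zP$ and $\kappa=2\sqrt n/(1-|z|)$.
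- **Complex H-matrices.** If $|N|$ has spectral radius below one, take $\kappa=2\|(I-|N|)^{-1}\|$. The scaling that makes $I-N$ diagonally dominant need not be known.

## 3 Repeated squaring without normality

**Theorem 6.** *Let $k\ge1$ and $\eta\le(k+1)^{-5/2}/300$. Let $N=N_0,N_1,\dots,N_{k-1}$ be contractions such that each $N_{j+1}$ is an $\eta$-approximation of $N_j^2$, and suppose $\|N^{2^k}\|\le\eta$. Then their squaring preconditioner satisfies*
$$\big\|(I-Z(I-N))^t\big\|\le2^{(k+3)/2-t}\qquad\text{for all }t\ge0 .$$

Thus the iteration $x\leftarrow x+Z(b-(I-N)x)$ reaches relative error $\varepsilon$ in $O(k+\log(1/\varepsilon))$ steps. The proof is in Appendix A.

For a lazy walk on a strongly connected Eulerian graph, let $N$ be the normalized adjacency matrix. The vector of square roots of the degrees is fixed by $N$ and $N^*$, and hence by every approximation in the chain and its adjoint. On its orthogonal complement $\|N\|<1$, so Theorem 6 applies there. The squaring solver therefore works on all such graphs.

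### 3.1 Proof sketch

The error at level $j$ is naturally measured by the Hermitian part of $I-N^{2^j}$. These norms differ greatly between levels. Following an idea from [8], we use a weighted sum of all of them.

The main step is to bound $(I-N)^{-1}$ between the norms of *different* levels. If $H^{(s)}$ is twice the Hermitian part of $I-N^s$, we show that
$$\big\|(H^{(s)})^{1/2}(I-N)^{-1}(H^{(s')})^{1/2}\big\|\le11\sqrt{ss'} .$$
For normal $N$ this is a scalar inequality. In general we derive it from Parseval's identity and the boundedness of $R_N(I-zN)^{-1}L_N$ on the unit disk. The latter function is essentially the characteristic function of a contraction [20]. An exact recursion then shows that errors grow only by a factor $1+O(1/k)$ per level.

## 4 Sparsifying squares with complex and block entries

Fix positive numbers $d_1,\dots,d_n$. Let $D=\operatorname{diag}(d)\otimes I_r$ and $\rho=\max_ud_u/\min_ud_u$. For $0<\gamma<1$, call $A$ *$\gamma$-dominated* if the $u$th row and the $u$th column of $|A|$ each sum to at most $(1-\gamma)d_u$, for every $u$. By the Schur test, its *normalization* $D^{-1/2}AD^{-1/2}$ then has norm at most $1-\gamma$.

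**Theorem 7.** *Let $A$ be $\gamma$-dominated, with at most $m\ge n$ nonzero blocks and normalization $N$. Let $0<\eta<1$. For some $\Lambda=(r\log(2n\rho/\gamma)/\eta)^{O(1)}$, a randomized algorithm using $O(m\Lambda)$ operations returns, with high probability, a $\gamma$-dominated matrix with $O(n\Lambda)$ nonzero blocks whose normalization is an $\eta$-approximation of $N^2$.*

The proof is in Appendix B. As in [3, 7], we split the graph into expanders, sample edges, and repair the degrees. With phases this is no longer enough. If the edges have phases $e^{\pm i\theta}$, sampling makes an error of order $\theta$ on constant vectors, while Definition 3 may allow only order $\theta^2$.

We add two steps. First we choose a basis at each vertex in which all functions of low energy are nearly constant. In these bases the excess error is a single skew-Hermitian $r\times r$ matrix per expander. We then cancel it by multiplying all edges of that expander by one unitary matrix, which leaves the degrees unchanged.

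## 5 Outlook

**Logarithmic factors.** We have not optimized the exponents, and we do not claim to improve the known running times for Hermitian or real matrices. It would be interesting to know whether constant $\eta$ suffices in Theorem 6.

**Finite precision arithmetic.** Our bounds count arithmetic operations. We have not analyzed rounding errors or implemented the method.

**Other classes of matrices.** Theorem 6 uses no graph structure, so it gives a solver for any class of contractions that admits sparsified squaring. There are limits to such extensions: Laplacians with positive semidefinite matrix weights are as hard as general linear systems [14].

## A Proof of Theorem 6

### A.1 Notation

For $H\succeq0$ write $\|x\|_H=(x^*Hx)^{1/2}$. If $P$ is a contraction and $B=I-P$, expanding the products gives
$$B+B^*=B^*B+R_P^2=BB^*+L_P^2.\tag{1}$$
The defects of a power telescope:
$$R_{P^s}^2=\sum_{a=0}^{s-1}(P^*)^aR_P^2P^a,\qquad L_{P^s}^2=\sum_{a=0}^{s-1}P^aL_P^2(P^*)^a.\tag{2}$$

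### A.2 Comparing the chain with the true powers

Properties of the following kind appear in [3]. We prove the form we need.

**Lemma 8.** *Let $\tilde P$ be a contraction that $\delta$-approximates $P$. Then $\tilde P^2$ is a $(\delta+\delta^2)$-approximation of $P^2$. Moreover, every $\eta$-approximation of $\tilde P$ is a $(\delta+(1+2\delta)\eta)$-approximation of $P$.*

*Proof.* Let $L,R$ be the defects of $P$. By Definition 3, $\tilde P-P=LCR$ with $\|C\|\le\delta$. Therefore
$$|x^*(\tilde P^2-P^2)y|\le\delta\|LP^*x\|\|Ry\|+\delta\|Lx\|\|RPy\|+\delta^2\|Lx\|\|Ry\|.$$
Cauchy–Schwarz and (2) give the first claim.

The singular value decomposition shows that $P^*L=RP^*$. Hence
$$I-\tilde P^*\tilde P\preceq R(I-P^*C-C^*P)R\preceq(1+2\delta)R^2 .$$
Likewise $I-\tilde P\tilde P^*\preceq(1+2\delta)L^2$. The triangle inequality gives the second claim. ∎

### A.3 Bounding the inverse between different levels

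**Lemma 9.** *Let $P$ be a contraction of spectral radius below one. Put $G=(I-P)^{-1}$ and $H^{(s)}=2I-P^s-(P^s)^*$. For all integers $s,s'\ge1$,*
$$\big\|(H^{(s)})^{1/2}\,G\,(H^{(s')})^{1/2}\big\|\le11\sqrt{ss'} .$$

*Proof.* Replacing $P$ by $P^*$ if necessary, assume $s\ge s'$. By (1), the norm in question equals that of
$$\begin{bmatrix}I-P^s\\ R_{P^s}\end{bmatrix}G\begin{bmatrix}I-P^{s'}&L_{P^{s'}}\end{bmatrix}.$$
Since $G(I-P^{s'})=\sum_{b<s'}P^b$, the upper left block has norm at most $2s'$. Next,
$$\sum_{b\ge0}\|R_{P^s}P^bv\|^2=\sum_{b\ge0}\big(\|P^bv\|^2-\|P^{b+s}v\|^2\big)\le s\|v\|^2 .$$
By Cauchy–Schwarz, the lower left block has norm at most $\sqrt{ss'}$. The same argument for $P^*$ bounds the upper right block by $\sqrt{ss'}$.

For the last block, let $L,R$ be the defects of $P$ and put $\Theta(z)=R(I-zP)^{-1}L$. We claim that $\|\Theta(z)\|\le2$ for $|z|\le1$. Let $H=2I-zP-(zP)^*$. Applying (1) to $zP$ gives $H\succeq R^2$ and $H\succeq L^2$. If $u=(I-zP)^{-1}Lv$, then
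$$\|u\|_H^2=2\operatorname{Re}(u^*Lv)\le2\|u\|_H\|v\| .$$
So $\|Ru\|\le\|u\|_H\le2\|v\|$, as claimed.

For $|z|<1$ we have
$$\sum_{a\ge0}z^aRP^aGL=R(I-zP)^{-1}GL=\frac{\Theta(1)-z\Theta(z)}{1-z},$$
and the right side has norm at most $4/|1-z|$. Apply Parseval's identity on the circle $|z|^2=1-1/(2s)$. On this circle $|1-z|^{-2}$ has mean $2s$, and $|z|^{2a}\ge1/e$ for $a<2s$. Thus
$$\sum_{a<2s}\|RP^aGLv\|^2\le32e\,s\|v\|^2\le100s\|v\|^2 .$$
The first identity in (2) now gives $\|R_{P^s}GP^bL\|^2\le100s$ for every $b<s'$. The second gives $\|R_{P^s}GL_{P^{s'}}\|^2\le100ss'$.

The squared norms of the four blocks sum to at most $106ss'$, which proves the lemma. ∎

### A.4 A recursion for the error

*Proof of Theorem 6.* For $0\le j\le k$ define
$$P_j=N^{2^j},\qquad B_j=I-P_j,\qquad G_j=B_j^{-1},\qquad H_j=B_j+B_j^*,\qquad F_j=\sum_{l=j}^k2^{j-l}H_l .$$
The inverses exist because $\|P_k\|\le\eta<1$. Also $H_k\succeq I$, so every $F_j$ is positive definite.

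First, $N_j$ is a $3j\eta$-approximation of $P_j$. This holds for $j=0$. If it holds for $j$, then $(3j\eta)^2\le\eta$, so Lemma 8 shows that $N_j^2$ is a $(3j+1)\eta$-approximation of $P_{j+1}$. Passing to $N_{j+1}$ adds at most $2\eta$. Hence every $N_j$ is a $\delta$-approximation of $P_j$, where
$$\delta=\tfrac1{100}(k+1)^{-3/2}.$$

Second, the norm of $F_j^{1/2}G_jF_j^{1/2}$ equals that of the block matrix with blocks $2^{j-(l+l')/2}H_l^{1/2}G_jH_{l'}^{1/2}$, for $j\le l,l'\le k$. Lemma 9, applied to $P_j$, bounds each block by $11$. Therefore
$$\|F_j^{1/2}G_jF_j^{1/2}\|\le\Gamma:=11(k+1).\tag{3}$$

We measure the error of $Z_j$ by
$$\Delta_j=B_j-B_jZ_jB_j,\qquad\epsilon_j=\|F_j^{-1/2}\Delta_jF_j^{-1/2}\|,$$
so that $Z_j=G_j-G_j\Delta_jG_j$. Since $\Delta_k=B_kP_k$, we have $\epsilon_k\le2\delta$.

Fix $j<k$. Drop the index $j$, denote the index $j+1$ by a prime, and put $E=N_j-P_j$. We have
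$$B(I+N_j)=B'+BE,\qquad(I+N_j)B=B'+EB,\qquad B^2+B'=2B .$$
Substituting these into Definition 2 gives the exact recursion
$$2\Delta=(I+BEG')\,\Delta'\,(I+G'EB)-BE-EB-BEG'EB.\tag{4}$$

By (1) and (2), both squared defects of $P_j$ are bounded above by each of $I$, $H$ and $F'$. By (1), also $\|By\|\le\|y\|_H$ and $\|B^*x\|\le\|x\|_H$. Definition 3 therefore yields
$$|x^*EBy|\le\delta\min(\|x\|_H,\|x\|_{F'})\,\|y\|_H,$$
$$|x^*BEy|\le\delta\,\|x\|_H\min(\|y\|_H,\|y\|_{F'}).$$
Combining these with (3) at level $j+1$,
$$\|G'EBy\|_{F'}\le\Gamma\delta\|y\|_H,\qquad\|(BEG')^*x\|_{F'}\le\Gamma\delta\|x\|_H .$$
Since $\Gamma\delta\le1$, equation (4) implies
$$\begin{aligned}2|x^*\Delta y|&\le\epsilon'\big(\|x\|_{F'}+\Gamma\delta\|x\|_H\big)\big(\|y\|_{F'}+\Gamma\delta\|y\|_H\big)+3\delta\|x\|_H\|y\|_H\\&\le\epsilon'(1+\Gamma^2\delta^2)\|x\|_{F'+H}\|y\|_{F'+H}+3\delta\|x\|_H\|y\|_H .\end{aligned}$$
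Now $(F'+H)+H=2F$, so Cauchy–Schwarz gives
$$\epsilon_j\le\max\{(1+\Gamma^2\delta^2)\epsilon_{j+1},\,3\delta\}.$$
As $k\Gamma^2\delta^2\le0.0121$, we obtain $\epsilon_0\le4\delta$.

Finally, $I-Z(I-N)=G_0\Delta_0$. By (3), its operator norm with respect to $\|\cdot\|_{F_0}$ is at most $4\Gamma\delta\le1/2$. The theorem follows from $2^{-k}I\preceq F_0\preceq8I$. ∎

## B Proof of Theorem 7

We may assume that $r$, $1/\eta$ and $\log(\rho/\gamma)$ are at most $n$. Otherwise the exact square $AD^{-1}A$, which is $\gamma$-dominated, can be returned within the stated bounds. All dimensions and numbers of random steps below are then polynomial in $n$, so a union bound covers their failure probabilities.

### B.1 Notation and quoted results

A *network* $\mathcal G$ is a bipartite multigraph. Each edge $e=(u,v)$ joins a left vertex to a right vertex, and has a weight $w_e>0$ and a unitary label $U_e\in\mathbb C^{r\times r}$. Its matrix $A_{\mathcal G}$ has $(u,v)$ block $\sum_{e=(u,v)}w_eU_e$.

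Every contraction is the average of two unitary matrices: write each singular value as $(e^{i\theta}+e^{-i\theta})/2$. So, as in [13], any block matrix $A$ is the matrix of a network with two edges of weight $\|A_{uv}\|/2$ for each nonzero block. We call this the *standard network* of $A$.

In this appendix $|\cdot|$ is the Euclidean norm on $\mathbb C^r$ and $\deg(v)$ is the weighted degree. For a function $f$ from the vertices to $\mathbb C^r$, put
$$\|f\|_{\mathcal G}^2=\sum_v\deg(v)|f_v|^2,\qquad\mathcal E(f)=\sum_{e=(u,v)}w_e|f_u-U_ef_v|^2,\qquad\mathcal E_\gamma(f)=\mathcal E(f)+\gamma\|f\|_{\mathcal G}^2 .$$
Note that $\mathcal E(f)\le2\|f\|_{\mathcal G}^2$. We identify $c\in\mathbb C^r$ with a constant function.

A network $\tilde{\mathcal G}$ is a *$\delta$-sparsifier* of $\mathcal G$ if it has the same degrees and, for all $f,h$,
$$|f_{\rm left}^*(A_{\tilde{\mathcal G}}-A_{\mathcal G})h_{\rm right}|\le\delta\sqrt{\mathcal E_\gamma(f)\,\mathcal E_\gamma(h)},\tag{5}$$
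where the energies are those of $\mathcal G$. This relation is preserved by three operations:

- taking unions of edge sets, by Cauchy–Schwarz;
- identifying vertices on the same side;
- changing basis by unitary matrices $g_v$, which replaces $U_e$ by $g_u^*U_eg_v$.

Suppose the degrees on both sides are at most $(1-\gamma)d_u$, and write $A=A_{\mathcal G}$. Then $A$ and $A_{\tilde{\mathcal G}}$ are $\gamma$-dominated. For $f=(x,y)$ we have $\mathcal E_\gamma(f)\le x^*Dx+y^*Dy-2\operatorname{Re}x^*Ay$. Taking $f=(x,D^{-1}A^*x)$ and $h=(D^{-1}Ay,y)$ in (5) shows that *the normalization of $A_{\tilde{\mathcal G}}$ is a $\delta$-approximation of the normalization of $A$.*

We use the following published results.

- **Expander decomposition** [17]. Given a graph with $m$ edges and $0<\phi<1$, one can partition its vertices in $O(\phi^{-1}m\log^4m)$ time so that, with high probability, each part induces a graph of conductance at least $\phi$ and $O(\phi m\log^3m)$ edges join different parts.
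- **Cheeger's inequality** [9]. A graph of conductance $\phi$ has normalized spectral gap at least $\phi^2/2$.
- **The Araki–Yamagami inequality** [4]. In the Frobenius norm, $\|(X^*X)^{1/2}-(Y^*Y)^{1/2}\|_{\rm Fr}\le\sqrt2\|X-Y\|_{\rm Fr}$.
- **Matrix Bernstein** [21, Theorem 6.1.1]. Let $S$ be a sum of independent centered $p\times p'$ matrices, each of norm at most $a$. If $\|\mathbb ESS^*\|$ and $\|\mathbb ES^*S\|$ are at most $v$, then $\Pr(\|S\|\ge t)\le(p+p')\exp(-t^2/(2v+2at/3))$.

### B.2 Choosing a basis at each vertex

A network has *gap at least $\beta$*, where $0<\beta\le1$, if every scalar function $\psi$ with degree-weighted mean zero satisfies
$$\beta\sum_v\deg(v)|\psi_v|^2\le\sum_ew_e|\psi_u-\psi_v|^2 .$$
This condition ignores the labels. A network is *$K$-aligned* if for every $f$ there is a constant $c\in\mathbb C^r$ with
$$\|f-c\|_{\mathcal G}^2+\mathcal E_\gamma(c)\le K\,\mathcal E_\gamma(f).$$

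The next lemma rounds low eigenvectors to unitary matrices, as in [5]. We need control in every direction of $\mathbb C^r$ separately, so we round in order of increasing energy.

**Lemma 10.** *A network with gap at least $\beta$ can, with high probability, be made $O(r^3/\beta^2)$-aligned by a change of basis. The cost is $r^{O(1)}\beta^{-1}\log(n/\gamma)$ operations per edge.*

*Proof.* Scale the weights so that the degrees sum to one. Orthogonality below refers to $\|\cdot\|_{\mathcal G}$.

*Step 1: orthonormal functions of low energy are nearly orthonormal at each vertex.* Let $f_1,\dots,f_j$ be orthonormal. Let $X_v$ be the $r\times j$ matrix of their values at $v$, and put $S_v=(X_v^*X_v)^{1/2}$. We claim that
$$\sum_v\deg(v)\|S_v-I\|_{\rm Fr}^2\le\frac4\beta\sum_{i\le j}\mathcal E(f_i).\tag{6}$$
Let $\bar S=\sum_v\deg(v)S_v$ and $\sigma=\sum_v\deg(v)\|S_v-\bar S\|_{\rm Fr}^2$. Replacing $X_v$ by $U_eX_v$ does not change $S_v$. So the gap and the Araki–Yamagami inequality give $\sigma\le(2/\beta)\sum_i\mathcal E(f_i)$.

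By orthonormality, $I-\bar S^2=\sum_v\deg(v)(S_v-\bar S)^2$. Hence $0\preceq\bar S\preceq I$ and
$$\|I-\bar S\|_{\rm Fr}^2\le\operatorname{tr}(I-\bar S^2)=\sigma .$$
The left side of (6) equals $\sigma+\|I-\bar S\|_{\rm Fr}^2$, which proves the claim.

*Step 2: computing the functions of low energy.* Let $\mathcal L$ be the self-adjoint operator with quadratic form $\mathcal E$, and let $0\le\lambda_1\le\lambda_2\le\dots\le2$ be its eigenvalues. Apply (6) to the first $r+1$ eigenvectors. Every $S_v$ is then singular, so
$$\lambda_{r+1}\ge2\alpha,\qquad\alpha:=\frac{\beta}{8(r+1)}.$$

We use randomized subspace iteration [11]. Let $\Omega$ be a complex Gaussian matrix with $r$ columns, in orthonormal coordinates. Let $\mathcal X$ be an $r$-dimensional space containing the range of $(I-\mathcal L/2)^T\Omega$. Let $\Omega_1$ be the $r\times r$ component of $\Omega$ along the first $r$ eigenvectors. It is Gaussian, and $\|\Omega\|\|\Omega_1^{-1}\|\le n^{O(1)}$ with high probability.

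Suppose $f$ lies in the span of the eigenvectors with $\lambda_i\le\alpha$. Some vector of $\mathcal X$ has the same first $r$ eigencomponents as $f$, and lies within distance
$$\left(\frac{1-\alpha}{1-\alpha/2}\right)^T\|\Omega\|\|\Omega_1^{-1}\|\,\|f\|_{\mathcal G}$$
of it. For a suitable $T=O(\alpha^{-1}\log(n/\gamma))$, this is at most $\sqrt\gamma\|f\|_{\mathcal G}$.

For general $f$, the component along the other eigenvectors has squared norm at most $\mathcal E(f)/\alpha$. Thus for every $f$ there is $f'\in\mathcal X$ with
$$\|f-f'\|_{\mathcal G}^2\le\frac2\alpha\mathcal E_\gamma(f),\qquad\mathcal E(f')\le2\mathcal E(f)+4\|f-f'\|_{\mathcal G}^2\le\frac{10}\alpha\mathcal E_\gamma(f).\tag{7}$$

*Step 3: rounding.* Choose an orthonormal basis $f_1,\dots,f_r$ of $\mathcal X$ that diagonalizes $\mathcal E$, with energies $\theta_1\le\dots\le\theta_r$. At each vertex compute a QR factorization
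$$[f_1(v)\ \cdots\ f_r(v)]=g_vT_v,$$
with $g_v$ unitary and $T_v$ upper triangular with nonnegative diagonal.

Fix $v$ and $j$, and let $t=\|S_v-I\|_{\rm Fr}$ for the first $j$ functions. We claim that $|f_j(v)-g_ve_j|\le6t$. If $t\ge1/2$, this follows from $|f_j(v)|\le1+t$. Otherwise write the leading $j\times j$ block of $T_v$ as
$$\begin{bmatrix}T'&b\\0&\tau\end{bmatrix}.$$
Its Gram matrix is $S_v^2$, so its singular values lie in $[1-t,1+t]$. Hence $|\tau-1|\le t$ and $\|T'^{-1}\|\le2$. The vector $T'^*b$ is an off-diagonal part of $S_v^2$, so $|T'^*b|\le2t+t^2$. Thus $|b|\le5t$, and the claim follows.

By (6), $\|f_j-ge_j\|_{\mathcal G}^2\le144r\theta_j/\beta$. For $f'=\sum_jc_jf_j$, Cauchy–Schwarz gives
$$\|f'-gc\|_{\mathcal G}^2\le\frac{144r^2}\beta\sum_j|c_j|^2\theta_j=\frac{144r^2}\beta\,\mathcal E(f').$$
Together with (7), this gives $\|f-gc\|_{\mathcal G}^2=O(r^3/\beta^2)\,\mathcal E_\gamma(f)$. Also $\mathcal E_\gamma(gc)\le2\mathcal E_\gamma(f)+6\|f-gc\|_{\mathcal G}^2$. In the bases $g_v$, the function $gc$ becomes the constant $c$. ∎

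### B.3 Sampling and correcting the labels

**Lemma 11.** *Let $\mathcal G$ be $K$-aligned with $n'$ vertices, and let $0<\zeta\le1/4$. With high probability we can construct an $O(K\zeta)$-sparsifier with $O((n'+r)\zeta^{-2}\log n)$ edges. The cost is $r^{O(1)}\log n$ operations per input or output edge. If $\mathcal G$ is complete bipartite with identity labels and weights $a_ub_v$, its edges need not be listed, and the cost is $r^{O(1)}\log n$ per output edge.*

*Proof.* Scale so that $\sum_ew_e=1$. The degrees on each side then sum to one. Put $J_e=I-U_e$, so that
$$J_e^*J_e=J_eJ_e^*=J_e+J_e^* .$$
Define
$$\Phi=\gamma I+\sum_ew_eJ_e^*J_e,\qquad\ell_e=w_e\left(\frac1{\deg(u)}+\frac1{\deg(v)}+\operatorname{tr}(\Phi^{-1}J_e^*J_e)\right).$$
Then $\sum_e\ell_e\le n'+r$ and $\Phi\preceq5I$.

*The construction* has three steps.

1. Draw $q=C(n'+r)\zeta^{-2}\log n$ edges independently with probabilities $p_e\propto\ell_e$, where $C$ is a large constant. Give each draw weight $w_e/(qp_e)$.
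2. Divide these weights by $1+\zeta$, and restore the original degrees by adding edges labelled $I$. Call the result $\mathcal G'$.
3. Put $\Xi=\sum_{\mathcal G'}w_eJ_e-\sum_{\mathcal G}w_eJ_e$ and $\Psi=(\Xi-\Xi^*)/(2i)$. Multiply every label of $\mathcal G'$ on the left by the unitary matrix $Q=e^{i\Psi}$, and call the result $\tilde{\mathcal G}$.

One draw adds at most $\deg(v)(n'+r)/q$ to the degree of $v$. By Bernstein's inequality, step 1 preserves all degrees within a factor $1\pm\zeta$. The deficits in step 2 therefore lie in $[0,2\zeta\deg(v)]$, and their totals on the two sides agree. Pairing them greedily takes at most $n'$ edges.

*Concentration.* Let $x$ be a function on the left vertices, $y$ a function on the right vertices, and $c,c'\in\mathbb C^r$. Put
$$\nu^2=\|x\|_{\mathcal G}^2+c^*\Phi c,\qquad\nu_e^2=|x_u|^2+|J_ec|^2,$$
and define $\nu',\nu_e'$ in the same way from $(y,c')$. Then $\sum_ew_e\nu_e^2\le\nu^2$ and $w_e\nu_e^2\le\ell_e\nu^2$, and likewise with primes. Consider the four sesquilinear forms
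$$x_u^*U_ey_v,\qquad x_u^*J_ec',\qquad c^*J_ey_v,\qquad(J_ec)^*(J_ec').\tag{8}$$
Let $b_e$ be any one of them. Then $|b_e|\le\nu_e\nu_e'$.

In coordinates that are orthonormal for $\nu$ and $\nu'$, let $X_e$ be the matrix of $w_eb_e$. Let $Y_e,Y_e'$ be the matrices of $w_e\nu_e^2$ and $w_e\nu_e'^2$. The preceding inequalities give
$$\|X_e\|\le\ell_e,\qquad X_eX_e^*\preceq\ell_eY_e,\qquad X_e^*X_e\preceq\ell_eY_e',\qquad\sum_eY_e\preceq I,\qquad\sum_eY_e'\preceq I .$$
Matrix Bernstein applies with $a=2(n'+r)/q$ and $v=(n'+r)/q$. It shows that step 1 changes $\sum_ew_eb_e$ by at most $\zeta\nu\nu'$, simultaneously for all $x,y,c,c'$. The division in step 2 adds at most $\zeta\nu\nu'$ to this error. The new edges have $J_e=0$, and by Cauchy–Schwarz they add at most $2\zeta\nu\nu'$. Thus, for each form in (8),
$$\Big|\sum_{\mathcal G'}w_eb_e-\sum_{\mathcal G}w_eb_e\Big|\le4\zeta\nu\nu'.\tag{9}$$

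*The remaining error.* Expand
$$(x_u+c)^*U_e(y_v+c')=\big[x_u^*c'+c^*y_v+c^*c'\big]+x_u^*U_ey_v-x_u^*J_ec'-c^*J_ey_v-c^*J_ec' .$$
The weighted sum of the bracket depends only on the degrees. The next three terms are covered by (9). So is the contribution of the Hermitian part of $J_e$ to the last term, since that part is $\frac12J_e^*J_e$. Therefore
$$(x+c)^*(A_{\mathcal G'}-A_{\mathcal G})(y+c')=-i\,c^*\Psi c'+O(\zeta)\nu\nu'.\tag{10}$$

Apply (9) to the second form with $x$ constant and $c=0$, and to the third with $y$ constant and $c'=0$. This bounds both $|\Xi z|$ and $|\Xi^*z|$ by $4\zeta(z^*\Phi z)^{1/2}$, for every $z\in\mathbb C^r$. Hence
$$|(Q-I)z|=|(Q-I)^*z|\le|\Psi z|\le4\zeta(z^*\Phi z)^{1/2}\le9\zeta|z|.\tag{11}$$

*The correction.* Step 3 changes the left side of (10) by
$$\sum_{\mathcal G'}w_e\,(x_u+c)^*(Q-I)\,U_e(y_v+c').\tag{12}$$
By (11), $\sum_{\mathcal G'}w_e|(Q-I)^*(x_u+c)|^2=O(\zeta^2)\nu^2$. Also
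$$U_e(y_v+c')-c'=U_ey_v-J_ec' ,$$
and the weighted sum of squares of these vectors over $\mathcal G'$ is $O(\nu'^2)$, by (9) for the fourth form.

We may therefore replace $U_e(y_v+c')$ by $c'$ in (12), at cost $O(\zeta)\nu\nu'$. By (11), we may then drop $x_u$ at the same cost. What remains is $c^*(Q-I)c'$. Since $|e^{it}-1-it|\le t^2/2$ for real $t$,
$$|c^*(Q-I)c'-i\,c^*\Psi c'|\le\tfrac12|\Psi c|\,|\Psi c'|=O(\zeta^2)\nu\nu' .$$
This cancels the first term of (10), leaving
$$|(x+c)^*(A_{\tilde{\mathcal G}}-A_{\mathcal G})(y+c')|=O(\zeta)\nu\nu' .$$

Given $f$ and $h$, take the constants $c,c'$ supplied by alignment, and set $x=f_{\rm left}-c$ and $y=h_{\rm right}-c'$. Since $c^*\Phi c\le\mathcal E_\gamma(c)$, we have $\nu^2\le K\mathcal E_\gamma(f)$ and $\nu'^2\le K\mathcal E_\gamma(h)$. This proves (5) with $\delta=O(K\zeta)$.

Finally, if all labels equal $I$, an edge can be drawn by choosing a uniform vertex and then a neighbor in proportion to edge weight. For product weights this needs only the prefix sums of $a$ and $b$. ∎

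### B.4 Combining the pieces

*Proof of Theorem 7.* Put $\delta=\eta/6$. Starting from $AD^{-1}A$, whose normalization is $N^2$, we make three successive $\delta$-approximations. Each is $\gamma$-dominated. By Lemma 8, the total error is at most $5\delta\le\eta$.

*Squaring implicitly.* Take the standard network of $A$. For each index $v$, form a complete bipartite network between the edges $e$ with right end $v$ and the edges $e'$ with left end $v$. Give the pair $(e,e')$ weight $w_ew_{e'}/d_v$ and label $U_eU_{e'}$. Identify $e$ with its left end and $e'$ with its right end. The union of these networks has matrix $AD^{-1}A$ and degrees at most $(1-\gamma)d_u$.

Before the identification, the bases $g_e=U_e$ and $g_{e'}=U_{e'}^*$ turn all labels into $I$. A complete bipartite graph with product weights has gap at least $1$. Taking $c$ to be the mean of $f$ shows that each of these networks is $1$-aligned. They have $O(m)$ vertices in total. The last part of Lemma 11 gives a $\delta$-sparsifier of their union in $O(m\Lambda)$ operations.

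*Removing small blocks.* Form the matrix of this sparsifier, and delete the blocks of norm below $\delta\gamma\min_ud_u/n$. The normalization changes by at most $\delta\gamma$ in norm. Its squared defects are at least $\gamma I$, so this is a $\delta$-approximation.

*Sparsifying expanders.* Divide the remaining blocks into $O(\log(n\rho/(\delta\gamma)))$ classes, with norms within a factor $2$ in each class. A class defines a simple bipartite graph on $2n$ vertices. Apply expander decomposition with $\phi=\Theta(\log^{-3}n)$, small enough that at most half the edges are cut. Repeat on the cut edges until at most $n$ remain, and keep those unchanged.

This gives edge-disjoint pieces with $O(n\log n)$ vertices in total per class. By Cheeger's inequality, the standard network of each piece has gap at least $\phi^2/4$. Lemma 10 makes it $K$-aligned with $K=O(r^3\phi^{-4})$. Apply Lemma 11 with $\zeta$ a small multiple of $\delta/K$, and undo the change of basis. The union is a $\delta$-sparsifier with $O(n\Lambda)$ edges, and it is computed in $O(m\Lambda)$ operations. ∎

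## C Proof of Theorem 4

We may assume $r\le n$ and $\log\kappa\le n$, since otherwise Gaussian elimination meets the bound. A *solver of accuracy $\varepsilon$* for $M$ is a linear map $S$ with $\|Sb-M^{-1}b\|\le\varepsilon\|M^{-1}b\|$ for all $b$.

**Lemma 12.** *Let $A$ be $\gamma$-dominated, with at most $m\ge n$ nonzero blocks. With high probability, a solver of accuracy $\varepsilon\le1/2$ for $D-A$ can be built and applied in $m\,(r\log(2n\rho/\gamma))^{O(1)}\log(1/\varepsilon)$ operations.*

*Proof.* The normalization $N_0$ of $A$ has norm at most $1-\gamma$. Choose $k=O(\log(2/\gamma))$ so that
$$(1-\gamma)^{2^k}\le\eta:=(k+1)^{-5/2}/300 .$$
Apply Theorem 7 repeatedly, with the same $D$ and $\gamma$, to obtain $N_1,\dots,N_{k-1}$. By Theorem 6, $O(k+\log(\rho/\varepsilon))$ preconditioned iterations from zero give a solver of accuracy $\varepsilon/\sqrt\rho$ for $I-N_0$. Since $D-A=D^{1/2}(I-N_0)D^{1/2}$, this suffices. ∎

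It remains to find a scaling under which the matrix of Theorem 4 is dominated. We use the method of successively halving a diagonal shift from [1, 6].

*Proof of Theorem 4.* Let $B=|N|$. For $0<\alpha\le1$ put
$$W_\alpha=((1+\alpha)I-B)^{-1}=\sum_{j\ge0}(1+\alpha)^{-j-1}B^j .$$
This matrix is nonnegative. Every power of $\alpha W_\alpha$ is a convex combination of powers of $B$, so it has norm at most $\kappa$.

*A scaling gives solvers.* Call real vectors $x,y$ an *$\alpha$-scaling* if all entries of
$$((1+\alpha)I-B)x\qquad\text{and}\qquad((1+\alpha)I-B^{\mathsf T})y$$
lie in $[1/2,3/2]$. Multiplying by $W_\alpha$ or its transpose shows that the entries of $x$ and $y$ lie between $1/4$ and $3\sqrt n\kappa/(2\alpha)$. With $\gamma=\alpha/(6\sqrt n\kappa)$, it follows that
$$Bx\le(1-\gamma)(1+\alpha)x,\qquad B^{\mathsf T}y\le(1-\gamma)(1+\alpha)y .$$
So the matrix with blocks $y_uN_{uv}x_v$ is $\gamma$-dominated for $d_u=(1+\alpha)x_uy_u$. The same holds with $B$ in place of $N$, and for the transpose of that matrix.

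The condition numbers of these scalings, as well as $\rho$ and $1/\gamma$, are polynomial in $n\kappa/\alpha$. Lemma 12 therefore gives solvers for $(1+\alpha)I-N$, for $(1+\alpha)I-B$, and for the transpose of the latter.

*Solvers give the next scaling.* A $1$-scaling is obtained by applying $O(\log(n\kappa))$ terms of the series for $W_1$ and $W_1^{\mathsf T}$ to the all-ones vector. Given an $\alpha$-scaling, put $T=\alpha W_\alpha$ and use
$$W_{\alpha/2}=\alpha^{-1}\sum_{j\ge0}2^{-j}T^{j+1}.$$
The $j$th term has norm at most $2^{-j}\kappa/\alpha$. A solver of accuracy $\varepsilon_0$ applies a matrix $\tilde T$ with $\|\tilde T-T\|\le\varepsilon_0\kappa$. Expanding the product gives
$$\|\tilde T^j-T^j\|\le\kappa\big((1+\varepsilon_0\kappa^2)^j-1\big).$$
So $O(\log(n\kappa/\alpha))$ terms, with $\varepsilon_0=(\alpha/(n\kappa))^{O(1)}$, approximate $W_{\alpha/2}\mathbf 1$ and $W_{\alpha/2}^{\mathsf T}\mathbf 1$ to within $1/(4\kappa)$. Since $\|(1+\alpha/2)I-B\|\le2\kappa$, the real parts of these approximations form an $(\alpha/2)$-scaling.

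*Removing the shift.* After $O(\log\kappa)$ halvings we reach $1/(8\kappa)<\alpha\le1/(4\kappa)$. Let $M=I-N$, and let $S$ be a solver of accuracy $1/8$ for $M+\alpha I$. Since $\|M^{-1}\|\le\kappa$, we have $\|\alpha(M+\alpha I)^{-1}\|\le1/3$. Hence
$$\|I-SM\|\le\|\alpha(M+\alpha I)^{-1}\|+\tfrac18\|(M+\alpha I)^{-1}M\|\le\tfrac13+\tfrac18\cdot\tfrac43=\tfrac12 .$$
Starting from zero, $\lceil\log_2(1/\varepsilon)\rceil$ steps of $\tilde x\leftarrow\tilde x+S(b-M\tilde x)$ give the required accuracy. Building the scalings and performing each step cost $m\,r^{O(1)}\log^{O(1)}(n\kappa)$ operations. A union bound over the solvers that were built completes the proof. ∎
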